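\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Soliton resolution for undamped Klein-Gordon equations]
{Soliton resolution for undamped Klein-Gordon equations with a large power in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_{tt}-\Delta u+u=|u|^{p-1}u$ on $\R^2$, with no damping. For large $p$ we prove soliton resolution for all radial solutions of energy at most $c/\log p$: a solution either blows up in finite time, or is asymptotic in the energy norm to the sum of an equilibrium and a free wave. This range extends to a constant times $p/\log p$ times the ground state energy, and the number of excited states in it tends to infinity with~$p$. Dissipation is replaced by a Liouville theorem for nonradiative solutions, which we deduce from Bernstein's inequality, scaling, and the maximum principle.
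\end{abstract}

\maketitle

\section{Introduction}

The soliton resolution conjecture predicts that a global solution of a focusing dispersive equation eventually splits into solitons and free radiation. For radial solutions of the energy critical wave equation this is a theorem, due to Duyckaerts, Kenig, and Merle~\cite{DKM} in dimension three; see Jendrej and Lawrie~\cite{JL} for higher dimensions. The three-dimensional proof detects radiation outside light cones. A Klein-Gordon wave travels more slowly than light and leaves no energy there, so the subcritical problem calls for a different mechanism.

Burq, Raugel, and Schlag obtained one by adding a term $2\alpha u_t$ to the equation. They showed that global radial solutions converge to an equilibrium if $\alpha$ is a positive constant~\cite{BRS1}, and then treated $\alpha=(1+t)^{-a}$ with $a<\frac13$~\cite{BRS2}. The damped equations were proposed as a substitute for the Hamiltonian problem $\alpha=0$, which is the subject of this paper.

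For the undamped equation with a pure power, the classification of solutions has remained tied to the ground state. Below its energy a solution scatters or blows up, by Payne and Sattinger~\cite{PS} and Ibrahim, Masmoudi, and Nakanishi~\cite{IMN}. Slightly above its energy, scattering to the ground state is the only further possibility, as shown by Nakanishi and Schlag~\cite{NS1,NS2} for the cubic equation in $\R^3$, and by Krieger, Nakanishi, and Schlag~\cite{KNS} for even solutions on the line. G\'omez and Krieger~\cite{GK} have recently obtained effective bounds in this regime. For a Schr\"odinger equation with a potential and small mass, Nakanishi~\cite{Na} reached energies slightly above the first excited state. To go further one must exclude all solutions which stay localized without being stationary. The sine-Gordon breather shows that this depends on the nonlinearity, and it is delicate even for small periodic solutions~\cite{KMM,GGSZ}. Global attraction to solitary waves at all energies is known for models whose nonlinearity is concentrated at a point, by work of Komech and Komech~\cite{KK} and Kopylova~\cite{Ko}.

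We consider
\begin{equation}\tag*{$(KG)$}\label{KG}
\begin{split}
&u_{tt}-\Delta u+u=f(u),\qquad f(u)=|u|^{p-1}u,\\
&\vec u(0)\in\calH=H^1_{rad}(\R^2)\times L^2_{rad}(\R^2),
\end{split}
\end{equation}
where $u$ is real and $\vec u=(u,u_t)$. Every $p<\infty$ is energy subcritical. The conserved energy is
\[
E(\vec u)=\frac12\|\vec u\|_{\calH}^2-\int_{\R^2}F(u)\,dx,\qquad F(u)=\frac{|u|^{p+1}}{p+1}.
\]
An \emph{equilibrium} is a solution $Q\in H^1_{rad}$ of $-\Delta Q+Q=f(Q)$, and $S_0(t)$ denotes the free Klein-Gordon group. Our hypothesis is
\begin{equation}\tag*{$(H)$}\label{H}
p\ge p_0,\qquad E(\vec u)\le \frac{c_0}{\log p}.
\end{equation}
We prove the following two theorems.

\begin{theorem}\label{th:main}
There exist absolute constants $p_0,c_0>0$ such that any solution of \ref{KG} satisfying \ref{H}
\begin{enumerate}
\item either blows up in finite positive time,
\item or exists for all $t\ge0$, and there are an equilibrium $Q$, possibly zero, and $\vec u_+\in\calH$ such that
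\begin{equation}\label{eq:res}
\lim_{t\to\infty}\|\vec u(t)-(Q,0)-S_0(t)\vec u_+\|_{\calH}=0 .
\end{equation}
In this case $E(\vec u)=E(Q,0)+\frac12\|\vec u_+\|_{\calH}^2$.
\end{enumerate}
\end{theorem}

The energy bound in \ref{H} has to be measured against the energies of the equilibria.

\begin{theorem}\label{th:second}
There exist absolute constants $c,C>0$ with the following properties for $p\ge p_0$.
\begin{enumerate}
\item The ground state has energy at most $C/p$. The number of equilibria of energy at most $c_0/\log p$ is finite and at least $c\sqrt{p/\log p}$.
\item The data satisfying \ref{H} for which \eqref{eq:res} holds with $Q\ne0$ form a meagre subset of $\calH$. A generic solution in this range thus scatters or blows up.
\end{enumerate}
\end{theorem}

Hence, for any given $K$, soliton resolution holds up to $K$ times the ground state energy, and beyond the first $K$ excited states, once $p$ is large enough. No a priori bound on the solution and no spectral condition is assumed. In particular, there are no radial breathers in this range. To our knowledge, Theorem~\ref{th:main} is the first resolution result for an undamped pure power Klein-Gordon equation at energies which include excited states. It does not settle the whole conjecture: we say nothing about arbitrary energies for fixed $p$, about nonradial data, or about dimension three.

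The essential step is a rigidity statement. A bounded solution defined for all times will be called \emph{nonradiative} if its components with time frequency $|\tau|>1$ have zero Cauchy data at $r=\infty$; see Definition~\ref{def:NR}. Every weak limit of late time translates of a global solution has this property.

\begin{theorem}\label{th:Liouville}
There exist absolute constants $\eta,p_0>0$ such that, if $p\ge p_0$ and $u$ is a nonradiative solution of \ref{KG} with
\begin{equation}\label{eq:hyp}
\sup_{t\in\R}\int_t^{t+1}\|u(t')\|_{H^1}^2\,dt'\le\frac{\eta^2}{\log p},
\end{equation}
then either $u$ is independent of time, or $|u|\le\frac12$ everywhere.
\end{theorem}

The second alternative falls under small data scattering theory. The first is obtained by applying the maximum principle to $v=u_t$ in the region $r\ge\rho=p^{-6}$. There the nonlinearity is exponentially small in $p$, so the time spectrum of $v$ lies in $[-1,1]$ up to negligible errors. Bernstein's inequality then makes $\sup_t|v(t,r)|$ essentially subharmonic, and hence nonincreasing in $r$. In the region $r<\rho$ the solution is large and may change sign many times. We cross this region by treating $r$ as the evolution variable, and we show that scaling forces a Robin condition $rv_r\approx\frac2p v$ at $r=\rho$. Its sign is incompatible with a maximum on the boundary, and so $v=0$.

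Several ingredients come from earlier work. The observation that limit trajectories have their time spectrum in the gap is taken from~\cite{KK}, where it is combined with the Titchmarsh theorem; see also~\cite{Co}. That argument needs an exactly compact spectrum, which we do not have. The use of a two-sided Duhamel formula for the nonscattering part of a radial solution follows Tao~\cite{Tao}. Our analysis for $r<\rho$ is guided by the description of planar Lane-Emden solutions with large exponent as towers of Liouville bubbles~\cite{RW,GGP,IS}, although we use no result from those papers.

The paper is organized as follows. Section~\ref{sec:basic} collects basic facts. In Section~\ref{sec:bound} we show that global solutions are bounded, starting from the convexity argument of Cazenave~\cite{Caz}. Section~\ref{sec:NR} constructs nonradiative limits. Theorem~\ref{th:Liouville} is proved in Section~\ref{sec:Liouville}, and Theorems~\ref{th:main} and~\ref{th:second} in Section~\ref{sec:main}. Appendix~\ref{app:lin} contains the linear estimates near an equilibrium, and Appendix~\ref{app:count} the lower bound on the number of equilibria. The exponent $p$ is assumed to be large throughout.

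\section{Basic properties}\label{sec:basic}

\subsection{Local existence results}

Since $H^1(\R^2)\subset L^q$ for $2\le q<\infty$, the map $f:H^1\to L^2$ is Lipschitz on bounded sets. Each datum in $\calH$ therefore has a unique maximal solution, whose norm tends to infinity at any finite endpoint of its lifespan. The energy is conserved, and the time $t$ map is a homeomorphism between open subsets of $\calH$. Regularity in $H^2\times H^1$ is propagated, which justifies the integral identities of Section~\ref{sec:bound} by density.

We write $r=|x|$ and $\jp r=(1+r^2)^{1/2}$. Radial functions satisfy
\begin{equation}\label{eq:radial}
|\varphi(r)|^2\le Ch(r)\|\varphi\|_{H^1}^2,\qquad
|\varphi(r)-\varphi(r')|^2\le C|\log(r/r')|\,\|\varphi\|_{H^1}^2,
\end{equation}
where $h(r)=1/r$ for $r\ge1$ and $h(r)=1+|\log r|$ for $r\le1$. In particular, solutions are continuous in $(t,r)$ for $r>0$. The embedding $H^1_{rad}\subset L^q$ is compact for $2<q<\infty$, see~\cite{St}.

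\subsection{Multipliers in time}

For $m\in H^1(\R)$ and $g\in L^\infty(\R)$ we set $m(D)g=\check m*g$, where $\check m(t)=\frac1{2\pi}\int e^{it\tau}m(\tau)\,d\tau$. By Cauchy-Schwarz and Plancherel,
\begin{equation}\label{eq:Wiener}
\|\check m\|_{L^1}\le C\|m\|_{H^1}.
\end{equation}
For $0<\nu\le1$, choose a smooth function $0\le\chi_\nu\le1$, equal to $1$ on $[-1-\nu,1+\nu]$ and supported in $[-1-2\nu,1+2\nu]$, with $|\chi_\nu'|\le C/\nu$. Put $P_\nu=\chi_\nu(D)$. The kernel of $P_1$ is a fixed Schwartz function, so
\begin{equation}\label{eq:low}
\|\p_t^jP_1g\|_{L^\infty}\le C_j\sup_t\|g\|_{L^2(t,t+1)} .
\end{equation}
Bernstein's inequality \cite[Chapter 11]{Bo} states that $\|g'\|_{L^\infty}\le a\|g\|_{L^\infty}$ if $g$ is bounded and its Fourier transform is supported in $[-a,a]$. Thus
\begin{equation}\label{eq:Bern}
\|\p_t^2P_\nu g\|_{L^\infty}\le(1+2\nu)^2\|P_\nu g\|_{L^\infty}.
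\end{equation}
The exact value of this constant is essential below.

For $|\tau|>1$ and $0<r\le r'$, let $G_{r,r'}(\tau)$ be the solution, as a function of $r'$, of
\[
G''+\frac1{r'}G'+(\tau^2-1)G=0,\qquad G|_{r'=r}=0,\quad G'|_{r'=r}=\frac1r .
\]

\begin{lemma}\label{lem:G}
If $|\tau|\ge1+\nu$ and $0<\nu\le1$, then
\[
|G_{r,r'}(\tau)|+|\p_\tau G_{r,r'}(\tau)|\le \frac{C\jp{r'}}{\nu r|\tau|}.
\]
\end{lemma}

\begin{proof}
Let $\xi=\sqrt{\tau^2-1}$, so that $\xi^2\ge\nu\tau^2/2$. The quantity $G'^2+\xi^2G^2$ is nonincreasing in $r'$, whence $|G|\le1/(r\xi)$. The function $\p_\tau G$ solves the same equation with zero data and source $-2\tau G$. The same energy estimate gives $\xi|\p_\tau G|\le2|\tau|r'/(r\xi)$.
\end{proof}

\section{Boundedness of global solutions}\label{sec:bound}

In this section $u$ is a solution defined for all $t\ge0$, with energy $E$.

\subsection{Convexity argument and \texorpdfstring{$L^2$}{L2} bound}

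The first lemma is due to Cazenave~\cite{Caz}. We repeat the proof in order to see that the constants do not depend on $p$.

\begin{lemma}\label{lem:Caz}
One has $E\ge0$, and there is an absolute constant $C_0\ge4$ such that
\[
\limsup_{t\to\infty}\|u(t)\|_{L^2}^2\le4E,\qquad
\limsup_{t\to\infty}\int_t^{t+1}\|\vec u(t')\|_{\calH}^2\,dt'\le C_0E .
\]
\end{lemma}

\begin{proof}
Let $y=\|u\|_{L^2}^2$ and $y_*=\frac{2(p+1)}{p-1}E$. Then
\begin{equation}\label{eq:virial}
y''=(p+3)\|u_t\|_{L^2}^2+(p-1)\big(\|u\|_{H^1}^2-y_*\big).
\end{equation}
Suppose that $y>y_*$ and $y'\ge0$ at some time. Since $y''\ge(p-1)(y-y_*)$, it follows that $y\to\infty$. For large $t$ we then have $yy''\ge\frac{p+3}4y'^2$, so that $y^{-(p-1)/4}$ is concave, positive, and tends to zero. This is impossible. Hence $y'<0$ whenever $y>y_*$. Either $y\le y_*$ from some time on, or $y$ decreases to a limit, and that limit is $y_*$ because $y''\ge(p-1)(y-y_*)$. Thus $0\le\limsup y\le y_*$, which gives $E\ge0$ and the first bound.

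For the second, multiply \eqref{eq:virial} by a translate of a fixed nonnegative test function equal to $1$ on $[0,1]$, integrate by parts twice, and divide by $p-1$.
\end{proof}

\subsection{The bound in the energy space}

The uniform bound in~\cite{Caz} carries a restriction on the exponent, so we give a direct argument. It uses the classical fact that the flux of a null translation through its null hyperplane is a square, whatever the nonlinearity.

\begin{proposition}\label{prop:bound}
$\sup_{t\ge0}\|\vec u(t)\|_{\calH}<\infty$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $p$ and $u$. Let $e$ be the energy density, $\mathbf n$ a unit vector, and $g$ a smooth function with $g$ and $g'$ bounded. Local conservation of energy and momentum gives
\begin{equation}\label{eq:null}
\frac d{dt}\int g(t-\mathbf n\cdot x)\,(e+u_t\,\p_{\mathbf n}u)\,dx=\int g'(t-\mathbf n\cdot x)\,(u_t+\p_{\mathbf n}u)^2\,dx .
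\end{equation}
Let $I=[t_0,t_0+1]$ with $t_0\ge1$. By Lemma~\ref{lem:Caz}, there are times $t_-\in[t_0-1,t_0]$ and $t_+\in[t_0+1,t_0+2]$ at which $\|\vec u\|_{\calH}\le C$. Consider a cube $\mathcal C\subset I\times\R^2$ of side $\lambda\le1$, with edges parallel to the axes. Choose $g$ nondecreasing, with $|g|\le C\lambda$ and $g'(t-\mathbf n\cdot x)\ge1$ on $\mathcal C$. Integrating \eqref{eq:null} over $[t_-,t_+]$ and summing over $\mathbf n=(\pm1,0),(0,\pm1)$, we obtain
\[
\iint_{\mathcal C}|\nabla_{t,x}u|^2\le C\lambda .
\]
By Poincar\'e's inequality, $u$ is bounded in $BMO(\mathcal C_0)$, uniformly over the unit cubes $\mathcal C_0\subset I\times\R^2$. Its $L^2(\mathcal C_0)$ norm is bounded as well, so the John-Nirenberg inequality gives $\|u\|_{L^{4p-4}(\mathcal C_0)}\le C$. Hence
\[
\iint_{\mathcal C_0}|u|^{2p}\le\|u\|_{L^4(\mathcal C_0)}^2\|u\|_{L^{4p-4}(\mathcal C_0)}^{2p-2}\le C\|u\|_{H^1(\mathcal C_0)}^2 .
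\]
Summing over a partition into unit cubes and using Lemma~\ref{lem:Caz}, we find $\|f(u)\|_{L^2(I\times\R^2)}\le C$. Since $I$ also contains a time at which $\|\vec u\|_{\calH}\le C$, the linear energy estimate bounds $\vec u$ on all of $I$, uniformly in $t_0$.
\end{proof}

\section{Construction of nonradiative solutions}\label{sec:NR}

\begin{definition}\label{def:NR}
A solution $u$ of \ref{KG} is nonradiative if it is defined for all $t\in\R$, is bounded in $\calH$, and satisfies
\begin{equation}\label{eq:NR}
m(D)u(\cdot,r)=-\int_r^\infty(mG_{r,r'})(D)\,f(u)(\cdot,r')\,r'\,dr'
\end{equation}
for all $r>0$ and all $m\in C_c^\infty(\R\setminus[-1,1])$.
\end{definition}

The integral converges by \eqref{eq:radial}, \eqref{eq:Wiener} and Lemma~\ref{lem:G}. Equilibria are nonradiative, since both sides vanish for them.

\begin{proposition}\label{prop:limit}
Let $u$ be a solution defined for all $t\ge0$, with energy $E$, and let $t_n\to\infty$. Along a subsequence, $\vec u(t_n+t)\rightharpoonup\vec U(t)$ in $\calH$ for every $t$, where $U$ is a nonradiative solution satisfying
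\begin{equation}\label{eq:limitbounds}
\|U(t)\|_{L^2}^2\le4E,\qquad\int_t^{t+1}\|\vec U(t')\|_{\calH}^2\,dt'\le C_0E\qquad(t\in\R).
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bound}, the functions $u_n=u(t_n+\cdot)$ are uniformly bounded in $H^1$ and uniformly Lipschitz in $L^2$. After extraction, they converge in $C_{loc}(\R,L^{2p})$, and $\vec u(t_n)$ converges weakly. Passing to the limit in Duhamel's formula, we obtain weak convergence at every time to a bounded solution $\vec U$. Lemma~\ref{lem:Caz} gives \eqref{eq:limitbounds}. Also $u_n(t,r)\to U(t,r)$ for all $t$ and $r>0$, by \eqref{eq:radial}.

By translation, it suffices to prove \eqref{eq:NR} for $U$ at $t=0$. Fix $m$ and $r$, and define
\[
\Phi(t,r')=\frac1{2\pi}\int e^{-it\tau}m(\tau)G_{r,r'}(\tau)\,d\tau\quad(r'\ge r),\qquad\Phi(t,r')=0\quad(r'<r).
\]
Then $\|\Phi(\cdot,r')\|_{L^1}\le C\jp{r'}$. The function $G_{r,r'}$ is a combination of $J_0(\xi r')$ and $Y_0(\xi r')$, with $\xi=\sqrt{\tau^2-1}$ and coefficients smooth in $\tau$. Since $d\xi/d\tau\ne0$ on the support of $m$, the Bessel asymptotics and integration by parts in $\tau$ show that $\Phi$ and its derivatives decay rapidly as $r'\to\infty$, locally uniformly in $t$. Hence $\Phi\in C^\infty(\R,H^1)$. For the bilinear pairing associated with $r'dr'$, the jump of $\p_{r'}\Phi$ gives
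\[
\big\langle\varphi,(\p_t^2-\Delta+1)\Phi(t)\big\rangle=-\check m(-t)\varphi(r),\qquad\varphi\in H^1_{rad}.
\]
This source belongs to $L^1(\R,H^{-1})$. Therefore $S_0(-t)\vec\Phi(t)$ has limits $\vec\Phi_\pm$ in $L^2\times H^{-1}$ as $t\to\pm\infty$.

The form $\Omega(\vec u,\vec\Phi)=\langle u_t,\Phi\rangle-\langle u,\Phi_t\rangle$ is continuous on $\calH\times(L^2\times H^{-1})$ and invariant under $S_0$. Differentiating $\Omega(\vec u_n(t),\vec\Phi(t))$, we get
\begin{multline*}
\int_{-t_n}^{T-t_n}\Big(\check m(-t)u_n(t,r)+\langle f(u_n(t)),\Phi(t)\rangle\Big)dt\\
=\Omega\big(\vec u(T),\vec\Phi(T-t_n)\big)-\Omega\big(\vec u(0),\vec\Phi(-t_n)\big).
\end{multline*}
Let $T\to\infty$ along a fixed sequence for which $S_0(-T)\vec u(T)$ has a weak limit $\vec w$. The first term on the right tends to $\Omega(\vec w,S_0(-t_n)\vec\Phi_+)$. Now let $n\to\infty$. Free waves tend weakly to zero, so both terms on the right disappear. On the left we use dominated convergence, since $|u_n(t,r')|\le C\jp{r'}^{-1/2}$ for $r'\ge r$. The result is \eqref{eq:NR} at $t=0$.
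\end{proof}

\section{Proof of Theorem \ref{th:Liouville}}\label{sec:Liouville}

Throughout this section $u$ is nonradiative and satisfies \eqref{eq:hyp}. Constants $C$ are absolute. We first choose $\eta$ small, and then $p_0$ large depending on $\eta$. We use the notation
\begin{gather*}
\rho=p^{-6},\qquad k=\frac2{p-1},\qquad\theta(r)=2^{-p/2}\jp r^{-20},\\
s=\log r,\qquad v=u_t,\qquad[w]_r=\|w(\cdot,r)\|_{L^\infty(\R)} .
\end{gather*}
In the variables $(t,s)$ the equation reads
\begin{equation}\label{eq:side}
u_{ss}=r^2\big(u_{tt}+u-f(u)\big).
\end{equation}

\subsection{The exterior region}

\begin{lemma}\label{lem:high}
Let $w$ be a finite linear combination of time translates of time derivatives of $u$, and let $S$ be the same combination formed from $f(u)$. Suppose that $r\ge\rho$, that $[w]_r<\infty$, and that $[S]_{r'}\le A\jp{r'}^{-20}$ for $r'\ge r$. Then
\[
[(1-P_\nu)w]_r\le Cp^6A\,\nu^{-2}\jp r^{-17}\qquad(0<\nu\le1).
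\]
\end{lemma}

\begin{proof}
Translations and derivatives can be absorbed in $m$, so \eqref{eq:NR} holds for the pair $(w,S)$. Take $m(\tau)=(1-\chi_\nu(\tau))\chi_1(\tau/N)$. By Lemma~\ref{lem:G}, $\|mG_{r,r'}\|_{H^1}\le C\jp{r'}/(\nu^2r)$ uniformly in $N\ge1$. Apply \eqref{eq:Wiener}, integrate in $r'$, and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{lem:ext}
The following properties hold.
\begin{enumerate}
\item For $r\ge\rho$ and $0\le i\le6$,
\[
[u]_r\le C\eta\jp r^{-1/2}\le\tfrac14\jp r^{-1/2},\qquad[f^{(i)}(u)]_r\le\theta(r).
\]
\item The function $u$ is $C^4$ for $r>0$, and its derivatives up to order four are bounded on each strip $0<r_1\le r\le r_2$.
\item Let $\delta=\sup_{r\ge\rho}[v]_r$. Then $\delta\le C$, and $[v]_r\to0$ as $r\to\infty$. For $r\ge\rho$ and $0\le j\le3$,
\begin{equation}\label{eq:vder}
[\p_t^jv]_r\le C\delta,\qquad[\p_t^{j+1}f(u)]_r\le C\theta(r)\delta .
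\end{equation}
\item $[v_s]_\rho+[v_{st}]_\rho\le C\delta$ and $[u_s]_\rho\le1/(64\log p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $r_1\ge\rho$ and $[u]_r\le\frac12\jp r^{-1/4}$ for all $r\ge r_1$. By \eqref{eq:radial}, this is true for large $r_1$. Lemma~\ref{lem:high}, with $A=2^{-p}$, gives $[(1-P_1)u]_r\le\eta\jp r^{-1}$ for $r\ge r_1$. Since $h(r)\le C\jp r^{-1}\log p$ for $r\ge\rho$, we deduce from \eqref{eq:radial}, \eqref{eq:low} and \eqref{eq:hyp} that $[P_1u]_r\le C\eta\jp r^{-1/2}$. So the assumed bound improves to $C\eta\jp r^{-1/2}$. The map $r\mapsto[u]_r$ is continuous by \eqref{eq:radial}, and we may therefore decrease $r_1$ down to $\rho$. The bound on $f^{(i)}(u)$ follows for large $p$.

(2) We show by induction that $\sup_{r\ge\rho}[\p_t^ju]_r\le C$ for $j\le6$. Assume this for orders less than $j$. Let $w$ be a difference quotient in time of $\p_t^{j-1}u$, and let $M=\sup_{r\ge\rho}[w]_r$, which is finite. By the chain rule and (1), the corresponding source satisfies $[S]_r\le C\theta(r)(M+1)$. Also $[P_1w]_r\le C[u]_r$. Lemma~\ref{lem:high} gives
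\[
M\le C+Cp^62^{-p/2}(M+1).
\]
Thus $M\le C$ uniformly in the step of the difference quotient, which completes the induction.

By interpolation, $\p_t^ju$ is continuous in $(t,r)$ for $j\le5$ and $r\ge\rho$. By \eqref{eq:side}, $\p_t^ju_{ss}$, and hence $\p_t^ju_s$, are continuous and bounded on strips in $r\ge\rho$ for $j\le3$. The function $\tilde u=r^{1/2}u$ is continuous and bounded on every strip in $r>0$, and solves
\[
\tilde u_{rr}-\tilde u_{tt}=\tilde u-\frac{\tilde u}{4r^2}-r^{1/2}f(r^{-1/2}\tilde u).
\]
Represent it by d'Alembert's formula, with data on the line $r=2\rho$. The free part is $C^4$ with bounded derivatives on strips. The integral term has one more bounded continuous derivative than the right-hand side. Four iterations prove (2).

(3) We already know that $\delta\le C$. Let $M$ be the supremum of $[\p_t^jv]_r$ over $j\le3$ and $r\ge\rho$. Every term of $\p_t^{j+1}f(u)$ contains a factor $\p_t^iv$ with $i\le j$, so $[\p_t^{j+1}f(u)]_r\le C\theta(r)M$. By \eqref{eq:low} and Lemma~\ref{lem:high}, $M\le C\delta+Cp^62^{-p/2}M$, and \eqref{eq:vder} follows. In the same way $[v]_r\le C[u]_r+C\jp r^{-17}\to0$.

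(4) By \eqref{eq:side} and \eqref{eq:vder}, the functions $v$, $v_t$, $v_{ss}$, $v_{tss}$ are bounded by $C\delta$ for $\rho\le r\le e\rho$. Interpolation in $s$ gives the first estimate. The range $\rho\le r\le\rho^{1/2}$ has length $3\log p$ in the variable $s$. On it $|u|\le C\eta$ and $|u_{ss}|\le Cr^2$. Therefore $[u_s]_\rho\le C\eta/\log p+C\rho$, which gives the second.
\end{proof}

The next lemma expresses the subharmonicity mentioned in the introduction.

\begin{lemma}\label{lem:sub}
For $r\ge\rho$,
\begin{equation}\label{eq:sub}
[\Delta v-v]_r\le[v]_r+Cp^{-3}\jp r^{-3}\delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $r$ and take $\nu=p^{-3}\jp r^{-3}$. Lemma~\ref{lem:high} and \eqref{eq:vder} yield
\[
[(1-P_\nu)v]_r+[(1-P_\nu)v_{tt}]_r\le Cp^62^{-p/2}\nu^{-2}\jp r^{-17}\delta\le\nu\delta .
\]
By \eqref{eq:Bern},
\[
[v_{tt}]_r\le(1+2\nu)^2([v]_r+\nu\delta)+\nu\delta\le[v]_r+C\nu\delta .
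\]
Finally, $\Delta v-v=v_{tt}-f'(u)v$ and $[f'(u)v]_r\le\theta(r)\delta\le\nu\delta$.
\end{proof}

\subsection{An ordinary differential inequality}

For $r\le\rho$ we write $r=\rho e^{-\sigma}$ with $\sigma\ge0$. At a fixed time, $u$ will be an approximate solution of $y''+r^2f(y)=0$. Such a function is nearly affine in $\sigma$, except on short intervals where it is reflected. The next lemma shows that each reflection costs at most a power of $p$ in the linearized equation, and that reflections are far apart.

\begin{lemma}\label{lem:ODE}
Let $\ell=\log p$, and let $y\in C^2([0,\sigma_1])$ satisfy
\[
|y''+r^2f(y)-r^2y|\le r^{1/2},\qquad|y(0)|\le\frac14,\qquad|y'(0)|\le\frac1{64\ell}.
\]
Then, on $[0,\sigma_1]$,
\begin{equation}\label{eq:ODE1}
|y'|\le|y'(0)|+p^{-2}\le\frac1{32\ell},\qquad|y|\le1+\sigma,\qquad|y''+r^2f(y)|\le2r^{1/2}.
\end{equation}
Moreover, if $W=r^2f'(y)$ and $\omega=\max(\frac1{16},\sqrt W)$, then the solution of
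\[
Z''=4\omega^2Z,\qquad Z(0)=Z'(0)=1,
\]
satisfies $Z+Z'\le Ce^{\sigma/4}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Put $g=y''+r^2f(y)$ and $\mathcal E=\frac12y'^2+r^2F(y)$. As long as $|y'|\le1$, we have $|y|\le1+\sigma$ and $r^2|y|\le\rho r$, so that $|g|\le2r^{1/2}$. Since $\mathcal E'=y'g-2r^2F(y)\le|y'||g|$,
\[
\sqrt{2\mathcal E}\le|y'(0)|+\rho+4\rho^{1/2}\le|y'(0)|+p^{-2}.
\]
A continuity argument proves \eqref{eq:ODE1}.

\textbf{Step 2.} Let $\phi=\log W$. Wherever $|y|\ge\frac12$,
\begin{equation}\label{eq:phi}
\phi''=(p-1)\Big(\frac{y''}y-\frac{y'^2}{y^2}\Big)\le-\frac34e^\phi+4p^{-2},
\end{equation}
because $|g|\le2p^{-3}$. Let $J$ be a connected component of $\{W>2^{-8}\}$. On $J$ we have $|y|>1$, since $pr^2<2^{-8}$. Hence $W\le p(p+1)\mathcal E\le p^2$ and $\phi''\le-\frac12e^\phi$ on $J$.

By concavity, $J$ splits into at most two intervals on which $\phi$ is monotone. On either of them, let $\phi_*$ be the supremum of $\phi$. The quantity $\phi'^2+e^\phi$ decreases as we move towards the end where $\phi$ is largest, so $\phi'^2\ge e^{\phi_*}-e^\phi$. The integral of $\omega=e^{\phi/2}$ over this interval is thus at most
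\[
\int_{-\infty}^{\phi_*}\frac{e^{\phi/2}\,d\phi}{\sqrt{e^{\phi_*}-e^\phi}}=\pi .
\]
Furthermore, $\omega$ increases at most once on $J$, and takes values in $[\frac1{16},p]$. Consequently
\begin{equation}\label{eq:cost}
\int_J\big(2\omega+(\omega'/\omega)_+\big)\,d\sigma\le4\pi+\log(16p)\le2\ell .
\end{equation}

\textbf{Step 3.} We claim that the components are at distance at least $16\ell$ from $0$ and from one another. The first assertion follows from $|y(0)|\le\frac14$ and $|y'|\le1/(32\ell)$. For the second, take $a<b$ in different components. If $|y|\le\frac12$ somewhere in $[a,b]$, then $b-a\ge32\ell$ for the same reason. Otherwise \eqref{eq:phi} holds on $[a,b]$, and $\phi$ attains its minimum at an interior point $c$. There $\phi'(c)=0$ and $\phi''(c)\ge0$, so $e^{\phi(c)}\le6p^{-2}$. Using \eqref{eq:phi} again,
\[
1\le\phi(b)-\phi(c)\le2p^{-2}(b-c)^2 .
\]
Hence $b-a\ge p/2\ge16\ell$, as claimed.

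At most $\sigma/(16\ell)$ components therefore meet $[0,\sigma]$. Outside them $\omega=\frac1{16}$, and so \eqref{eq:cost} gives
\[
\int_0^\sigma\big(2\omega+(\omega'/\omega)_+\big)\le\frac\sigma8+\frac\sigma8 .
\]
The functions $Z$ and $Z'$ are positive, $\omega$ is Lipschitz, and
\[
(Z'+2\omega Z)'\le\big(2\omega+(\omega'/\omega)_+\big)(Z'+2\omega Z).
\]
Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The interior region}

\begin{lemma}\label{lem:int}
For $0<r\le\rho$,
\begin{equation}\label{eq:int}
[v]_r+[v_s]_r+r[v_t]_r\le C\delta\,e^{\sigma/4}.
\end{equation}
For every $t$, the function $y(\sigma)=u(t,\rho e^{-\sigma})$ satisfies the hypotheses of Lemma~\ref{lem:ODE} on every interval $[0,\sigma_1]$.
\end{lemma}

\begin{proof}
We make the bootstrap assumption
\begin{equation}\label{eq:boot}
[v]_r+r[v_t]_r\le r^{-1/2}\qquad(r_1\le r\le\rho).
\end{equation}
By Lemma~\ref{lem:ext}, it holds strictly at $r=\rho$, and its left-hand side is continuous in $r$. It suffices to deduce \eqref{eq:int} for $r_1\le r\le\rho$, since $C\delta e^{\sigma/4}\le\frac12r^{-1/2}$.

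Fix $t_0$ and put $y(\sigma)=u(t_0,r)$. By \eqref{eq:side} and \eqref{eq:boot},
\[
|y''+r^2f(y)-r^2y|=r^2|v_t|\le r^{1/2},
\]
so Lemma~\ref{lem:ODE} applies. Let $W$, $\omega$, $Z$ be as in that lemma. In the cone $|t-t_0|\le r$ we have $|u(t,r)-y|\le r[v]_r\le p^{-3}$. If $|y|\ge\frac12$, this implies $r^2f'(u)\le2W$. If $|y|<\frac12$, then $r^2f'(u)\le pr^2$. In both cases
\[
|r^2f'(u)-r^2|\le4\omega^2 .
\]
Set $X_\pm=v_s\pm rv_t$. Differentiating \eqref{eq:side} in time, we find
\[
(\p_\sigma\pm r\p_t)X_\pm=-\tfrac12X_\pm+\tfrac12X_\mp+\big(r^2f'(u)-r^2\big)v,\qquad\p_\sigma v=-\tfrac12(X_++X_-).
\]
The characteristics $t\pm r=\mathrm{const}$ and the lines $t=\mathrm{const}$ remain in the cone when followed towards $r=\rho$. Let $N(\sigma)$ and $Y(\sigma)$ be the suprema of $|v|$ and of $\max(|X_+|,|X_-|)$ over $|t-t_0|\le r$. Integration along these lines gives
\begin{align*}
N(\sigma)&\le N(0)+\int_0^\sigma Y\,d\sigma',\\
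e^{\sigma/2}Y(\sigma)&\le Y(0)+\int_0^\sigma e^{\sigma'/2}\big(\tfrac12Y+4\omega^2N\big)\,d\sigma' .
\end{align*}
The pair $(Z,Z')$ satisfies the corresponding equalities, and $N(0)+Y(0)\le C\delta$ by Lemma~\ref{lem:ext}. Since the kernels are nonnegative, $N\le C\delta Z$ and $Y\le C\delta Z'$. As $t_0$ is arbitrary, \eqref{eq:int} follows.
\end{proof}

\begin{lemma}\label{lem:gap}
There is a constant $C_p$ such that $[u_s]_r\le C_pr^{1/2}$ for $r\le\rho$. Moreover, either $|u|\le\frac12$ everywhere, or
\begin{equation}\label{eq:gap}
|u_s(t,\rho)|>\frac1{2p}\qquad\text{for all }t\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$ and let $y(\sigma)=u(t,r)$. By \eqref{eq:ODE1},
\[
|y''|\le2r^{1/2}+r^2(1+\sigma)^p\le C_pr^{1/2}.
\]
So $y'$ has a limit as $\sigma\to\infty$. This limit is zero, because $2\pi\int_0^\infty y'^2\,d\sigma\le\|u(t)\|_{H^1}^2$. The first assertion follows by integrating from $\sigma=\infty$.

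Suppose now that $|y'(0)|\le1/(2p)$. Then $|y'|\le1/p$ by \eqref{eq:ODE1}, whence
\[
r^2|f(y)|\le r^2(1+\sigma/p)^p\le\rho r\le r^{1/2}.
\]
Thus $|y''|\le3r^{1/2}$. Integrating twice, we get $|y'|\le6r^{1/2}$ and $|y-y(0)|\le12p^{-3}$. In particular, $|u_s(t,\rho)|\le6p^{-3}$ and $|u(t,\cdot)|\le\frac12$. The set of times at which $|u_s(t,\rho)|\le1/(2p)$ is therefore both open and closed.
\end{proof}

\subsection{The boundary condition at \texorpdfstring{$r=\rho$}{r=rho}}

From now on we assume \eqref{eq:gap}. Define
\[
\Lambda=u_s+ku,\qquad\beta(t)=\frac{ku_s(t,\rho)}{\Lambda(t,\rho)} .
\]
The function $\Lambda$ is the generator of the scaling symmetry of $\Delta u+f(u)=0$, applied to $u$. At $r=\rho$ we have $|ku/u_s|\le C\eta\le\frac12$, by Lemma~\ref{lem:ext} and \eqref{eq:gap}. Hence
\begin{equation}\label{eq:beta}
|\Lambda(t,\rho)|\ge\frac1{4p},\qquad\frac4{3p}\le\beta(t)\le\frac5p .
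\end{equation}

\begin{lemma}\label{lem:Robin}
$|v_s(t,\rho)-\beta(t)v(t,\rho)|\le Cp^{-3}\delta$ for all $t$.
\end{lemma}

\begin{proof}
We combine the Pohozaev identity with conservation of energy. Let
\begin{align*}
\Pi&=\tfrac12u_s^2+kuu_s+r^2F(u)+\tfrac12r^2(v^2-u^2),\\
e&=\tfrac12u_s^2-r^2F(u)+\tfrac12r^2(v^2+u^2).
\end{align*}
Using \eqref{eq:side} and $k(p+1)=2+2k$, one computes
\[
\p_s\Pi=2ke+r^2\big(\p_t(\Lambda v)+(1-2k)v^2-u^2\big),\qquad\p_te=\p_s(u_sv).
\]
Eliminating $e$, we obtain
\begin{equation}\label{eq:Poho}
\p_s\big(\p_t\Pi-2ku_sv\big)=r^2\big(\p_t^2(\Lambda v)+(1-2k)\p_t(v^2)-2uv\big).
\end{equation}
On the other hand,
\[
\p_t\Pi-2ku_sv=\Lambda v_s-ku_sv+r^2\big(f(u)+v_t-u\big)v .
\]
By \eqref{eq:ODE1} and Lemmas~\ref{lem:int} and~\ref{lem:gap}, both $\Pi$ and $u_sv$ tend to zero as $r\to0$, uniformly in $t$. We may thus integrate \eqref{eq:Poho} over $-\infty<s\le\log\rho$, in the sense of distributions in $t$. For $r\le\rho$ we have $|u|+|\Lambda|\le C(1+\sigma)$ and $|v|\le C\delta e^{\sigma/4}$, with $\delta\le C$. It follows that the function $g(t)=(\Lambda v_s-ku_sv)(t,\rho)$ can be written as
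\[
g=A_2''+A_1'+A_0,\qquad\|A_i\|_{L^\infty}\le C\rho^2\delta .
\]
In addition, $\|g'\|_{L^\infty}\le C\delta$ by Lemma~\ref{lem:ext}. Comparing $g$ with its mollification at scale $\lambda\le1$, we get
\[
\|g\|_{L^\infty}\le C(\lambda+\lambda^{-2}\rho^2)\delta .
\]
The choice $\lambda=p^{-4}$ gives $|g|\le Cp^{-4}\delta$. It remains to divide by $\Lambda$ and use \eqref{eq:beta}.
\end{proof}

\subsection{Conclusion of the proof}

Suppose that $\delta>0$. We introduce the barrier
\[
\zeta(r)=2-(\rho/r)^{1/(2p)},\qquad r\ge\rho .
\]
Since $\rho^{1/(2p)}\ge\frac12$, it satisfies
\[
1\le\zeta\le2,\qquad\zeta(\rho)=1,\qquad\zeta_s(\rho)=\frac1{2p},\qquad\Delta\zeta\le-\frac1{8p^2}\jp r^{-3}.
\]
Let $\Theta=\sup_{r\ge\rho}[v]_r/\zeta(r)$, so that $\delta\le2\Theta$. Choose a maximizing sequence $(t_n,r_n)$ for $|v|/\zeta$. Since $[v]_r\to0$ at infinity, we may assume that $r_n\to r_*\ge\rho$. By Lemma~\ref{lem:ext}(2), after extraction and for a suitable sign, $\pm v(t_n,\cdot)$ converges in $C^2_{loc}(0,\infty)$ to a function $V$ such that
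\[
V\le\Theta\zeta\quad\text{on }[\rho,\infty),\qquad V(r_*)=\Theta\zeta(r_*).
\]

If $r_*>\rho$, then $\Delta V\le\Theta\Delta\zeta\le-\frac18p^{-2}\jp{r_*}^{-3}\Theta$ at $r_*$. But $[v]_{r_*}\le V(r_*)$, so \eqref{eq:sub} gives $\Delta V\ge-Cp^{-3}\jp{r_*}^{-3}\Theta$ at the same point. This is impossible for large $p$.

If $r_*=\rho$, then $V_s(\rho)\le\Theta/(2p)$. But Lemma~\ref{lem:Robin} and \eqref{eq:beta} give $V_s(\rho)\ge\big(\frac4{3p}-Cp^{-3}\big)\Theta$, which is again impossible.

Hence $\delta=0$. By \eqref{eq:int}, $v$ also vanishes for $r\le\rho$, and Theorem~\ref{th:Liouville} is proved. \qed

\section{Proof of Theorems \ref{th:main} and \ref{th:second}}\label{sec:main}

We take $c_0=\eta^2/C_0$, with $\eta$ from Theorem~\ref{th:Liouville} and $C_0$ from Lemma~\ref{lem:Caz}. Let $\calQ$ be the set of nonzero equilibria with $\|Q\|_{H^1}^2\le\eta^2/\log p$. Equilibria are $C^2$ and decay exponentially. They satisfy
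\begin{equation}\label{eq:Nehari}
\|Q\|_{H^1}^2=\int|Q|^{p+1}\,dx=\frac{2(p+1)}{p-1}E(Q,0).
\end{equation}
Thus $\calQ$ contains every nonzero equilibrium of energy at most $c_0/\log p$, and $\|Q\|_{L^\infty}\ge1$ for $Q\in\calQ$.

\subsection{Spectral properties}

The linearized operator has no kernel, no internal mode, and no threshold resonance on radial functions. This is the static counterpart of Section~\ref{sec:Liouville}.

\begin{proposition}\label{prop:spec}
Let $Q\in\calQ$ and $H=-\Delta-f'(Q)$. For $0\le\kappa\le1$, the equation $H\psi=-\kappa^2\psi$ has no nonzero bounded radial solution. Moreover, $\calQ$ is finite.
\end{proposition}

\begin{proof}
The results of Section~\ref{sec:Liouville} apply to $u=Q$. Since $\|Q\|_{L^\infty}\ge1$, both \eqref{eq:gap} and \eqref{eq:beta} hold. Let $\psi\ne0$ be a real radial solution which is regular at the origin, and put $\delta_\psi=|\psi(\rho)|+|\psi_s(\rho)|>0$. We have
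\[
\psi_{ss}=r^2\big(\kappa^2-f'(Q)\big)\psi,\qquad\Lambda_{ss}=r^2\big(\Lambda+2Q-f'(Q)\Lambda\big).
\]
For $r\le\rho$ the first equation gives $|\psi_{ss}|\le4\omega^2|\psi|$. So $|\psi|\le\delta_\psi Z\le C\delta_\psi e^{\sigma/4}$ by Lemma~\ref{lem:ODE}. Next,
\[
\p_s(\Lambda\psi_s-\Lambda_s\psi)=r^2\big((\kappa^2-1)\Lambda-2Q\big)\psi,
\]
and the Wronskian vanishes at the origin. It is therefore $O(\rho^2\delta_\psi)$ at $r=\rho$, where also $\Lambda_s=kQ_s+O(\rho^2)$. By \eqref{eq:beta},
\[
|\psi_s(\rho)-\beta\psi(\rho)|\le Cp\rho^2\delta_\psi .
\]
It follows that $\psi(\rho)\ne0$. We normalize $\psi(\rho)=1$, and then $\psi_s(\rho)\ge1/p$.

Let $s_0=\log\rho$ and $\mu(s)=\max_{[s_0,s]}\psi_s\ge1/p$. As long as $\psi_s>0$ on $[s_0,s]$, we have $0<\psi(s')\le(p+s'-s_0)\mu(s)$ for $s_0\le s'\le s$. Since $\psi_{ss}\ge-r^2\theta(r)\psi$ there,
\[
\psi_s(s)\ge\mu(s)\Big(1-\int_{s_0}^\infty(p+s'-s_0)\,e^{2s'}\theta(e^{s'})\,ds'\Big)\ge\frac{\mu(s)}2\ge\frac1{2p}.
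\]
This bound therefore persists for all $s\ge s_0$, and $\psi$ is unbounded.

Functions in $H^2(\R^2)$ are bounded, so $H$ has no radial eigenvalue in $[-1,0]$. In particular $H+1:H^1_{rad}\to H^{-1}_{rad}$, which is Fredholm of index zero, is invertible. By the inverse function theorem, $Q$ is an isolated equilibrium, and so is $0$. Finally, $\calQ\cup\{0\}$ is compact in $H^1$, because $Q=(1-\Delta)^{-1}f(Q)$ and $H^1_{rad}\subset L^{2p}$ compactly. Hence $\calQ$ is finite.
\end{proof}

\subsection{Trajectories trapped near an equilibrium}

Fix $Q\in\calQ$. In this subsection constants may depend on $p$ and $Q$. On radial functions, $H+1$ has finitely many negative eigenvalues $-\mu_j^2$, where $\mu_j>0$, with exponentially decaying orthonormal eigenfunctions $\phi_j$. There is at least one, since
\[
\langle(H+1)Q,Q\rangle=(1-p)\int|Q|^{p+1}\,dx<0 .
\]
The remaining spectrum is $[1,\infty)$, and we denote the corresponding projection by $P_c$. Put
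\[
\|\varphi\|_*=\big\|\jp x^{6/(p-1)}\varphi\big\|_{L^{4(p-1)}} .
\]
By \eqref{eq:radial} and Rellich's theorem, $H^1_{rad}$ embeds compactly in the space defined by this norm.

\begin{lemma}\label{lem:trap}
There exist $\eps_Q,C>0$ with the following property. Let $u_1,u_2$ be solutions, bounded in $\calH$ for $t\ge0$, such that
\[
\sup_{t\ge0}\|u_i(t)-Q\|_*\le\eps\le\eps_Q,\qquad i=1,2 .
\]
Let $d=u_1-u_2$. Then $S_0(-t)\vec d(t)$ converges in $\calH$ as $t\to\infty$, and
\begin{equation}\label{eq:slave}
|\langle d_t(0)+\mu_1d(0),\phi_1\rangle|\le C\eps\|\vec d(0)\|_{\calH}.
\end{equation}
\end{lemma}

\begin{proof}
The difference solves $d_{tt}+(H+1)d=N$, where
\[
N=\mathcal Vd,\qquad\mathcal V=\int_0^1\big(f'(u_2+\lambda d)-f'(Q)\big)\,d\lambda .
\]
From $|f'(Q+\varphi)-f'(Q)|\le C(|Q|^{p-2}|\varphi|+|\varphi|^{p-1})$ and H\"older's inequality, we get $\|\jp x^6\mathcal V\|_{L^4}\le C\eps$. Hence
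\begin{equation}\label{eq:N}
\|\jp x^3N\|_{L^2}\le C\eps\|\jp x^{-3}d\|_{H^1}.
\end{equation}
The coefficients $a_j^\pm=\langle d_t\pm\mu_jd,\phi_j\rangle$ satisfy
\[
\dot a_j^\pm=\pm\mu_ja_j^\pm+\langle N,\phi_j\rangle .
\]
Let $X(T)=\|\jp x^{-3}d\|_{L^2([0,T],H^1)}$. We integrate the equation for $a_j^-$ forward from $0$, and that for $a_j^+$ backward from $T$. To $P_cd$ we apply Proposition~\ref{prop:lin}. In view of \eqref{eq:N}, this gives
\[
X(T)+\sum_{j,\pm}\|a_j^\pm\|_{L^2(0,T)}\le C\|\vec d(0)\|_{\calH}+C\sum_j|a_j^+(T)|+C\eps X(T).
\]
For small $\eps_Q$ the last term is absorbed on the left. The $a_j^+$ are bounded, so $X(\infty)<\infty$ and $a_j^\pm\in L^2(0,\infty)$. Their derivatives then belong to $L^2$ too, and thus $a_j^\pm(t)\to0$. Letting $T\to\infty$, we obtain $X(\infty)\le C\|\vec d(0)\|_{\calH}$.

Now $(1-P_c)\vec d(t)\to0$, and $S_0(-t)P_c\vec d(t)$ converges by \eqref{eq:N} and Proposition~\ref{prop:lin}. Finally,
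\[
a_1^+(0)=-\int_0^\infty e^{-\mu_1t}\langle N(t),\phi_1\rangle\,dt,
\]
which implies \eqref{eq:slave}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $u$ satisfy \ref{H} and exist for all $t\ge0$. By Proposition~\ref{prop:bound} its trajectory is bounded. The set $\mathcal A$ of weak limit points of $\vec u(t)$ as $t\to\infty$ is therefore nonempty, weakly compact, and weakly connected. By Proposition~\ref{prop:limit} and Theorem~\ref{th:Liouville},
\[
\mathcal A\subset(\calQ\times\{0\})\cup\mathcal Z,\qquad\mathcal Z=\big\{(\varphi_0,\varphi_1)\in\calH:\ \|\varphi_0\|_{L^\infty}\le\tfrac12\big\}.
\]
The set $\calQ\times\{0\}$ is finite, and $\mathcal Z$ is weakly closed and disjoint from it. So there are two cases.

\textbf{Case 1:} $\mathcal A=\{(Q,0)\}$ with $Q\in\calQ$. By compactness of the embedding, $\|u(t)-Q\|_*\to0$. Lemma~\ref{lem:trap}, applied to $u_1=u(T+\cdot)$ and $u_2=Q$ with $T$ large, gives \eqref{eq:res}.

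\textbf{Case 2:} $\mathcal A\subset\mathcal Z$. Let $\eps=c_0/\log p$. By \eqref{eq:limitbounds} and compactness,
\[
\limsup_{t\to\infty}\|u(t)\|_{L^q}^q\le2^{2-q}\cdot4\eps\qquad(2<q<\infty).
\]
Thus, for all $t$ beyond some $T$,
\[
\|\vec u(t)\|_{\calH}^2=2E+2\int F(u)\,dx\le3\eps,\qquad\|u(t)\|_{L^{8(p-3)}}\le1 .
\]
H\"older's inequality then gives $\|f(u)\|_{L^2}\le\|u\|_{L^8}^3$. We use the Strichartz estimate
\[
\|u\|_{L^3([T,T'],L^8)}\le C\big(\|\vec u(T)\|_{\calH}+\|f(u)\|_{L^1([T,T'],L^2)}\big),
\]
which follows from the $L^3_tW^{1/3,6}_x$ estimate for the planar Klein-Gordon equation (see for instance~\cite{KSV}) and Sobolev embedding. Its left-hand side $X$ satisfies $X\le C\sqrt\eps+CX^3$, with an absolute constant $C$. For large $p$, a continuity argument bounds $X$ uniformly in $T'$. Hence $f(u)\in L^1([T,\infty),L^2)$, and \eqref{eq:res} holds with $Q=0$.

In both cases $S_0(t)\vec u_+\rightharpoonup0$ and $u(t)\to Q$ in $L^{p+1}$, which yields the energy identity.
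\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second}]
Part (1) follows from Propositions~\ref{prop:spec} and~\ref{prop:count}.

For part (2), fix $Q\in\calQ$ and a small $\eps>0$. Let $\Gamma_Q$ be the set of data whose solutions are bounded and satisfy $\|u(t)-Q\|_*\le\eps$ for all $t\ge0$. The inequality \eqref{eq:slave} holds for the difference of any two points of $\Gamma_Q$, and hence of its closure. For small $\eps$, it fails for all nonzero multiples of $(\phi_1,\mu_1\phi_1)$. So $\Gamma_Q$ is nowhere dense.

If \ref{H} and \eqref{eq:res} hold with $Q\ne0$, then $Q\in\calQ$ and $\vec u(n)\in\Gamma_Q$ for some integer $n$. The time $n$ maps are homeomorphisms between open sets. The data in question therefore lie in a countable union of nowhere dense sets.
\end{proof}

\appendix

\section{Local smoothing for the linearized equation}\label{app:lin}

Let $Q\in\calQ$, $V=f'(Q)$, and $H=-\Delta-V$, acting on radial functions. Constants may depend on $p$ and $Q$. The following consequence of Proposition~\ref{prop:spec} is of a standard type. We give the proof because the threshold needs some care in dimension two, cf.~\cite{JN}.

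\begin{proposition}\label{prop:lin}
Let $w=P_cw$ solve $w_{tt}+(H+1)w=P_cN$. Then, uniformly in $T$,
\begin{equation}\label{eq:smooth}
\|\jp x^{-3}w\|_{L^2([0,T],H^1)}\le C\Big(\|\vec w(0)\|_{\calH}+\|\jp x^3N\|_{L^2([0,T],L^2)}\Big).
\end{equation}
If the right-hand side is finite for $T=\infty$, then $S_0(-t)\vec w(t)$ converges in $\calH$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We claim that
\begin{equation}\label{eq:LAP}
\|\jp x^{-3}(H-z)^{-1}P_c\jp x^{-3}\|_{L^2\to L^2}\le C\jp z^{-1/2},\qquad z\in\mathbb C\setminus[0,\infty).
\end{equation}
For $|z|$ bounded away from zero, this is the limiting absorption principle for a bounded, exponentially decaying potential, together with the absence of positive eigenvalues and the high energy bound~\cite{Ag,Ka1}. In that region it holds for $-\Delta$ as well.

Suppose that \eqref{eq:LAP} fails near zero, where the factor $P_c$ is irrelevant. Then there are $\kappa_n\to0$ with $\operatorname{Re}\kappa_n>0$, and radial functions $w_n\in H^2$, such that
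\[
\|\jp x^{-3}w_n\|_{L^2}=1,\qquad g_n=(H+\kappa_n^2)w_n,\qquad\|\jp x^3g_n\|_{L^2}\to0 .
\]
By elliptic regularity, we may assume that $w_n\to w$ in $L^2_{loc}$. Then $S_n=g_n+Vw_n$ converges to $S=Vw$ in $\jp x^{-3}L^2$. The kernel of $(-\Delta+\kappa^2)^{-1}$ is $\frac1{2\pi}K_0(\kappa|x-y|)$, and, with Euler's constant $\gamma$,
\[
|K_0(z)+\log(z/2)+\gamma|\le C|z|^{3/2}\qquad(\operatorname{Re}z>0).
\]
Consequently, in $\jp x^3L^2$,
\[
w_n=c_n-\frac1{2\pi}\log|\cdot|*S_n+o(1),\qquad c_n=-\frac{\log(\kappa_n/2)+\gamma}{2\pi}\int S_n\,dx .
\]
The constants $c_n$ must be bounded, and so $\int S\,dx=0$. Along a subsequence, $w_n$ converges strongly in $\jp x^3L^2$ to $w=c-\frac1{2\pi}\log|\cdot|*S$. This is a nonzero bounded radial solution of $Hw=0$, contrary to Proposition~\ref{prop:spec}. The claim is proved.

\textbf{Step 2.} Multiplying $(H-z)w=P_cg$ by $\jp x^{-6}\bar w$ and using \eqref{eq:LAP}, we see that the operator in \eqref{eq:LAP} is uniformly bounded from $L^2$ to $H^1$. The Laplace transform in time and Plancherel's theorem now give \eqref{eq:smooth} when $\vec w(0)=0$.

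Let $B=\sqrt{H+1}$ on the range of $P_c$, where $\|Bg\|_{L^2}\simeq\|g\|_{H^1}$. By Stone's formula and \eqref{eq:LAP}, the spectral projections of $B$ satisfy
\[
\|\jp x^{-3}1_J(B)P_c\jp x^{-3}\|_{L^2\to L^2}\le C|J|
\]
for all intervals $J$. So $B$ is absolutely continuous, and Kato's smoothing theorem~\cite{Ka2} gives
\begin{equation}\label{eq:Kato}
\|\jp x^{-3}e^{itB}P_cg\|_{L^2(\R,L^2)}\le C\|g\|_{L^2}.
\end{equation}
Applying this to $g$ and $Hg$, and using elliptic regularity, we get the same estimate with $H^2$ in place of $L^2_x$ on both sides. By interpolation it holds for $H^1$. This completes the proof of \eqref{eq:smooth}.

\textbf{Step 3.} By the dual of \eqref{eq:Kato}, the integrals $\int_0^\infty e^{\pm itB}P_cN\,dt$ converge in $L^2$. Hence $\vec w$ is asymptotic in $\calH$ to a solution of the homogeneous equation in the range of $P_c$, and we may assume that $N=0$. By density, we may also assume that $w=\chi(H)w$ for some $\chi\in C_c^\infty(0,\infty)$. Then $w$ and $w_t$ are bounded in $H^2$ and tend weakly to zero. The operator $\chi(H)-\chi(-\Delta)$ is compact on $L^2$, because the difference of the resolvents is compact. It follows that $\vec w-\chi(-\Delta)\vec w\to0$ in $\calH$.

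The function $\chi(-\Delta)w$ solves the free equation with source $\chi(-\Delta)Vw$, and $\jp x^3Vw\in L^2(\R,L^2)$ by \eqref{eq:Kato}. Since $\chi$ vanishes near zero, \eqref{eq:Kato} also holds with $e^{it\sqrt{1-\Delta}}\chi(-\Delta)$ in place of $e^{itB}P_c$. By duality, $S_0(-t)\chi(-\Delta)\vec w(t)$ converges.
\end{proof}

\section{Equilibria of low energy}\label{app:count}

\begin{proposition}\label{prop:count}
There is an absolute constant $C$ such that, for every integer $1\le n\le p$, there are at least $n$ pairs $\pm Q$ of nonzero equilibria with $E(Q,0)\le Cn^2/p$.
\end{proposition}

\begin{proof}
The even functional $J(\varphi)=E(\varphi,0)$ on $H^1_{rad}$ satisfies the Palais-Smale condition, is bounded below by a positive constant on a small sphere around zero, and tends to $-\infty$ at infinity on finite dimensional subspaces. By the symmetric mountain pass theorem~\cite{AR,BBF}, for any subspace $X$ of dimension $n$ it has at least $n$ pairs of critical points with values in $(0,\sup_XJ]$.

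Let $\lambda=p/n\ge1$, and fix $\chi\in C_c^\infty(0,1)$ equal to $1$ on $[\frac13,\frac23]$. Let $X$ be spanned by the functions
\[
\varphi_j(r)=\chi\big(\lambda^{-1}\log(1/r)-j\big),\qquad0\le j<n,
\]
which have disjoint supports in $e^{-p}\le r\le1$. We have $\|\nabla\varphi_j\|_{L^2}^2=C/\lambda$ and $|\varphi_j|\le C\lambda^{-1}|\log r|$. Thus
\[
a_j=\|\varphi_j\|_{H^1}^2\le C/\lambda,\qquad b_j=\int|\varphi_j|^{p+1}\,dx\ge e^{-2p}.
\]
Therefore
\[
\sup_XJ=\sum_j\sup_{c\in\R}J(c\varphi_j)\le\sum_ja_j^{\frac{p+1}{p-1}}b_j^{-\frac2{p-1}}\le\frac{Cn}\lambda=\frac{Cn^2}p .\qedhere
\]
\end{proof}

\end{document}
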